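\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Proposition}[Theorem]{Proposition}

\def\NN{\mathbb N}
\def\ZZ{\mathbb Z}
\def\CC{\mathbb C}
\def\PP{\mathbb P}
\def\Bc{\mathcal B}
\def\Ic{\mathcal I}
\def\Kc{\mathcal K}
\def\Oc{\mathcal O}
\def\Pc{\mathcal P}
\def\Sc{\mathcal S}

\begin{document}
\title{Log-concave $h$-vectors of bipartite graphs and polyominoes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the edge ring of any bipartite graph has a log-concave $h$-vector. Equivalently, the interior polynomial of any hypergraph is log-concave. We also show that Koszul Gorenstein edge rings of bipartite graphs are $\gamma$-positive, which proves the Charney--Davis conjecture for all simple polyominoes.
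\end{abstract}
\maketitle

\section*{Introduction}
The edge ring of a bipartite graph is the toric ring generated by the products of adjacent vertices. This class includes the rings defined by the $2$-minors of a generic matrix or a ladder, and the coordinate rings of simple polyominoes \cite{QSS}. Edge rings of bipartite graphs are Cohen--Macaulay, so their $h$-vectors are nonnegative. K\'alm\'an and Postnikov \cite{KP} identified the $h$-polynomial with the interior polynomial, which K\'alm\'an \cite{K} had introduced as a version of the Tutte polynomial for hypergraphs. Whether this polynomial is always unimodal, or even log-concave, has been an open problem. It is a special case of the questions on Cohen--Macaulay domains raised by Stanley \cite{Sta}.

Several cases are known. Unimodality holds in the Gorenstein case \cite{BR}, and log-concavity holds for ladders \cite{Ru}. If all vertices on one side have degree two, one obtains the $h$-vector of a graphic matroid. This is log-concave by a theorem of Huh \cite{Huh}, later extended to all matroids in \cite{ADH} and \cite{BST}. If each side contains a vertex adjacent to the whole other side, log-concavity follows from \cite{OT} and \cite{RU}.

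A second question concerns Koszul Gorenstein rings. Following Reiner and Welker \cite{RW}, one asks whether they satisfy the Charney--Davis inequality, or more strongly whether they are $\gamma$-positive. In general they need not \cite{DV}. Among polyominoes, the inequality is known for simple thin polyominoes, by Kummini and Veer \cite{KV}, and for those coming from planar distributive lattices, by Br\"and\'en \cite{Bra}.

In this paper we answer both questions affirmatively for bipartite graphs. For polyominoes, Herzog, Qureshi and Shikama \cite{HQS} encode binomials as admissible labelings and obtain squarefree initial ideals by following the signs of a labeling until a cycle closes. In Section~\ref{edgering} such a walk shows that an edge ring defines a multiplicity-free subvariety of a product of projective spaces. Its $h$-polynomial is then determined by a polymatroid, see Proposition~\ref{hilbert}.

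In Section~\ref{logconcave} we rescale the rows of the admissible labelings. This produces a projective variety on which the $h$-vector consists of intersection numbers of two nef divisors. Log-concavity follows, and the argument applies to every multiplicity-free variety over $\CC$ (Theorem~\ref{main} and Corollary~\ref{graphs}). The vector bundle and the substitution used there are adapted from the work of Berget, Eur, Spink and Tseng \cite{BEST} on matroids, and the use of the Khovanskii--Teissier inequalities goes back to Huh. Finally, in Section~\ref{classes} we give a counting formula for the $\gamma$-vector in the Koszul Gorenstein case (Theorem~\ref{gamma}) and apply our results to polyominoes.

\section{The edge ring of a bipartite graph}
\label{edgering}
Let $G$ be a connected bipartite simple graph with at least one edge. We call the vertices on its two sides {\em rows} $i\in[m]$ and {\em columns} $j\in[n]$, and write $ij$ for an edge. Let $E_i$ be the set of edges at the row $i$, and $N(i)$ the set of its neighbors. For a field $K$, the {\em edge ring} is
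\[
K[G]=K[u_iv_j: ij\in E(G)]=S/I_G,\qquad S=K[x_{ij}: ij\in E(G)].
\]
It has dimension $m+n-1$. Its Hilbert function does not depend on $K$, so we may take $K=\CC$. A disconnected graph gives a tensor product of such rings, and our conclusions pass to products of polynomials. Thus nothing is lost by assuming connectedness.

The Hilbert series of a standard graded algebra of dimension $d$ has the form $h(t)/(1-t)^d$. We call $h(t)=\sum_kh_kt^k$ its {\em $h$-polynomial} and $(h_k)$ its {\em $h$-vector}. A sequence of nonnegative numbers is {\em log-concave} if $h_k^2\geq h_{k-1}h_{k+1}$ for all $k$ and no zero lies between two nonzero terms. Such a sequence is unimodal.

An {\em admissible labeling} of $G$ is a function $\alpha\colon E(G)\to\ZZ$ whose values add up to zero at each vertex. The binomials $f_\alpha=x^{\alpha^+}-x^{\alpha^-}$ generate $I_G$. A cycle of $G$, traversed in a given direction, defines an admissible labeling: an edge gets the label $1$ if it is passed from its row to its column, and $-1$ otherwise.

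The next lemma is known; for (b) compare \cite[Section 12]{P}. We prove both parts by an argument similar to that of \cite[Theorem 2.1]{HQS}.

\begin{Lemma}
\label{cycles}
Let $J$ be the initial ideal of $I_G$ for any monomial order.
\begin{enumerate}
\item[{\em (a)}] $J$ is squarefree.
\item[{\em (b)}] The faces of maximal dimension of the simplicial complex of $J$ are spanning trees of $G$. If two of them, $F$ and $F'$, satisfy $|F\cap E_i|=|F'\cap E_i|$ for all $i$, then $F=F'$.
\end{enumerate}
\end{Lemma}

\begin{proof}
(a) Let $\alpha\neq0$ be admissible. Direct its positive edges from row to column and its negative edges from column to row. Each vertex that can be entered can also be left, so there is a directed cycle. The two terms of the binomial of this cycle divide the corresponding terms of $f_\alpha$. Hence all primitive binomials come from cycles. They form a universal Gr\"obner basis \cite[Lemma 4.6]{St}, and their terms are squarefree.

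(b) If $\alpha\neq0$ is admissible, one term of $f_\alpha$ lies in $J$. So the supports of $\alpha^+$ and $\alpha^-$ cannot both be faces. In particular no face contains a cycle. The largest faces have $m+n-1$ edges and are therefore spanning trees.

Suppose $F\neq F'$, and consider the components of the forest $F\cap F'$ on the vertex set of $G$. Direct the edges of $F\setminus F'$ from row to column and those of $F'\setminus F$ from column to row. Each of these arcs joins two different components.

Let $C$ be a component. As $F$ is connected, some edge of $F\setminus F'$ meets $C$. If it meets $C$ in a column, it enters $C$. If it meets $C$ in a row $i$, then by assumption $i$ also lies on an edge of $F'\setminus F$, and that edge enters $C$. Thus every component is entered by an arc, and there is a directed cycle of components. Adding paths inside the components, we obtain a cycle of $G$. Its labeling is positive only on edges of $F$ and negative only on edges of $F'$, a contradiction.
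\end{proof}

Let $V\subset\PP=\PP^{d_1}\times\cdots\times\PP^{d_m}$ be an irreducible complex variety of dimension $r$. We write $R(V)$ for its multihomogeneous coordinate ring, graded by total degree. It has dimension $m+r$. For $b\in\NN^m$ with $|b|=r$, the {\em multidegree} $\deg^bV$ is the degree of $H_1^{b_1}\cdots H_m^{b_m}$ on $V$, where $H_i$ is the hyperplane class of the $i$th factor. We set
\[
\Bc(V)=\{b:\deg^bV>0\},
\]
and call $V$ {\em multiplicity-free} if $\deg^bV=1$ for all $b\in\Bc(V)$. For $I\subset[m]$ let $\rho_V(I)$ be the dimension of the projection of $V$ to the factors indexed by $I$.

Grouping the variables of $S$ by rows, we have $\CC[G]=R(V_G)$ for an irreducible variety $V_G\subset\prod_i\PP^{|E_i|-1}$.

\begin{Corollary}
\label{free}
The variety $V_G$ is multiplicity-free.
\end{Corollary}

\begin{proof}
Multidegrees do not change on passing to an initial ideal, and they are additive over the components of maximal dimension \cite[Chapter 8]{MS}. By Lemma~\ref{cycles}(a), $\deg^bV_G$ is thus the number of faces $F$ with $|F\cap E_i|=b_i+1$ for all $i$. By Lemma~\ref{cycles}(b) there is at most one.
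\end{proof}

We need two results from the literature. In the second, $\PP^c\subset\PP^{d_i}$ denotes the span of the first $c+1$ coordinate points.

\begin{Theorem}
\label{quoted}
Let $V\subset\PP$ be as above.
\begin{enumerate}
\item[{\em (a)}] {\em (\cite[Theorem A]{CCLMZ})} $\Bc(V)$ consists of all $b\in\NN^m$ with $|b|=r$ and $\sum_{i\in I}b_i\leq\rho_V(I)$ for all $I\subset[m]$.
\item[{\em (b)}] {\em (Brion \cite{Br2})} If $V$ is multiplicity-free, it has a flat degeneration in $\PP$ to the reduced scheme
\[
V_0=\bigcup_{b\in\Bc(V)}\PP^{b_1}\times\cdots\times\PP^{b_m}.
\]
Moreover, for all $a\in\NN^m$ the map $H^0(\PP,\Oc(a))\to H^0(V,\Oc(a))$ is surjective and $H^i(V,\Oc(a))=0$ for $i>0$.
\end{enumerate}
\end{Theorem}

For $\ell\in\NN$ we set
\[
N_\ell(V)=|\{b-c:\ b\in\Bc(V),\ c\in\NN^m,\ |c|=\ell\}|.
\]
Cameron and Fink \cite{CF} used counts of this kind to describe K\'alm\'an's polynomials.

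\begin{Proposition}
\label{hilbert}
Let $V$ be multiplicity-free. Then the $h$-polynomial of $R(V)$ satisfies
\[
h(t)=t^m\sum_{\ell\geq0}N_\ell(V)(1-t)^\ell\qquad\text{for } 0<t<1.
\]
\end{Proposition}

\begin{proof}
Let $\Ic$ be the set of all $c\in\NN^m$ with $c\leq b$ for some $b\in\Bc(V)$. Number the coordinates of each factor starting from $0$. Consider a monomial which has positive degree in each group of variables, and let $c_i$ be the largest index that it involves in the $i$th group. The monomial is nonzero on $V_0$ if and only if $c\in\Ic$. Hence the Hilbert polynomial of $V_0$ is
\[
\sum_{c\in\Ic}\prod_{i=1}^m\binom{a_i+c_i-1}{c_i}.
\]
By Theorem~\ref{quoted}(b), this polynomial equals $\dim R(V)_a$ for every $a\in\NN^m$.

Set $q=1/(1-t)>1$. Then
\[
\sum_{a\geq0}\binom{a+c-1}{c}t^a=
\begin{cases}
(q-1)q^c, & \text{if $c>0$},\\
q=(q-1)\sum_{e\leq0}q^e, & \text{if $c=0$}.
\end{cases}
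\]
So the Hilbert series of $R(V)$ is $(q-1)^m\sum_eq^{e_1+\cdots+e_m}$, where $e$ runs over all vectors in $\ZZ^m$ with $e^+\in\Ic$. These are the vectors with $e\leq b$ for some $b\in\Bc(V)$. Exactly $N_\ell(V)$ of them have coordinate sum $r-\ell$. Since $q-1=tq$, the Hilbert series equals $t^mq^{m+r}\sum_\ell N_\ell(V)q^{-\ell}$, which is the assertion.
\end{proof}

For a set $I$ of rows, let $G_I$ be the graph formed by the edges at these rows. We denote by $N(I)$ its set of columns and by $c(I)$ the number of its components.

\begin{Corollary}
\label{depends}
The $h$-polynomial of $K[G]$ depends only on the function $\rho_G(I)=|N(I)|-c(I)$ on the subsets of $[m]$.
\end{Corollary}

\begin{proof}
The projection of $V_G$ to the factors in $I$ has coordinate ring $\CC[G_I]$, which has dimension $|I|+|N(I)|-c(I)$. Hence $\rho_{V_G}=\rho_G$. Now apply Corollary~\ref{free}, Theorem~\ref{quoted}(a) and Proposition~\ref{hilbert}.
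\end{proof}

\section{The $h$-vector of a multiplicity-free variety}
\label{logconcave}
The aim of this section is to write the $h$-vector as a sequence of intersection numbers. We fix a multiplicity-free variety $V\subset\PP$ of dimension $r$ and set $\rho=\rho_V$.

Choose a general point of $V$. The tangent space of $\PP$ at this point is a direct sum $W=W_1\oplus\cdots\oplus W_m$, with one summand for each factor. Let $L\subset W$ be the tangent space of $V$. By generic smoothness, the projection of $L$ to $\bigoplus_{i\in I}W_i$ has dimension $\rho(I)$. In particular $\rho$ is submodular, and by Theorem~\ref{quoted}(a), $\Bc(V)$ is the set of lattice points of its base polytope $P$. For a permutation $\sigma$ of $[m]$ we define $b^\sigma\in\NN^m$ by
\[
b^\sigma_{\sigma(a)}=\rho(\{\sigma(1),\ldots,\sigma(a)\})-\rho(\{\sigma(1),\ldots,\sigma(a-1)\}).
\]
By the greedy algorithm, $b^\sigma$ is the vertex of $P$ that maximizes each linear form $\lambda$ with $\lambda_{\sigma(1)}>\cdots>\lambda_{\sigma(m)}$.

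For $V=V_G$ we may take the point with all coordinates equal to $1$, since it lies in the dense torus orbit. Then $W^*$ is the space of complex labelings of the edges with sum zero at each row, and the annihilator of $L$ is the space of complex admissible labelings.

The torus $T=(\CC^*)^m$ acts on $W$, with $\tau\in T$ multiplying $W_i$ by $\tau_i$. Let $X$ be the permutohedral variety. This is a smooth projective toric variety of dimension $m-1$ with dense orbit $T/\CC^*$. It is covered by charts $U_\sigma\cong\CC^{m-1}$ with coordinates
\[
s_a=\tau_{\sigma(a+1)}/\tau_{\sigma(a)},\qquad a=1,\ldots,m-1.
\]
Its fixed points are the origins $p_\sigma\in U_\sigma$.

\begin{Lemma}
\label{bundle}
There is a $T$-stable subbundle $\Sc\subset X\times W$ whose fiber over the class of $\tau\in T$ is $\tau L$. The character $\tau_i$ occurs exactly $b^\sigma_i$ times in its fiber over $p_\sigma$.
\end{Lemma}

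\begin{proof}
Fix $\sigma$ and let $L_a=\{w\in L: w_{\sigma(1)}=\cdots=w_{\sigma(a)}=0\}$. Then $L_{a-1}/L_a$ has dimension $b^\sigma_{\sigma(a)}$ and embeds into $W_{\sigma(a)}$. Choose a basis of $L$ adapted to this filtration. To a basis vector $w\in L_{a-1}\setminus L_a$ we attach the section $\tau w/\tau_{\sigma(a)}$. Its component in $W_{\sigma(a')}$ is zero for $a'<a$ and is $s_a\cdots s_{a'-1}w_{\sigma(a')}$ for $a'\geq a$.

These sections are regular on $U_\sigma$. They are linearly independent at every point, because they are in block echelon form with constant leading components $w_{\sigma(a)}$. So they span a subbundle over $U_\sigma$, whose fiber over $p_\sigma$ is spanned by the leading components. The subbundles obtained for different $\sigma$ agree over the dense orbit and are $T$-stable there. Hence they glue to a $T$-stable subbundle.
\end{proof}

The map $\tau\mapsto[\tau_1^{-1}:\cdots:\tau_m^{-1}]$ extends to a morphism $X\to\PP^{m-1}$, as one sees on $U_\sigma$ by multiplying all entries by $\tau_{\sigma(m)}$. Let $\beta$ be the pullback of the hyperplane class. The corresponding line bundle is equivariant, with character $\tau_{\sigma(m)}$ over $p_\sigma$.

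\begin{Proposition}
\label{chern}
The $h$-vector of $R(V)$ is given by
\[
h_k=\int_Xc_k(\Sc^\vee)\,\beta^{m-1-k}\qquad\text{for } 0\leq k\leq m-1,
\]
and $h_k=0$ for $k\geq m$.
\end{Proposition}

\begin{proof}
Let $\Delta$ be the convex hull of the unit vectors $\epsilon_1,\ldots,\epsilon_m$, and let $Q=P+(-\ell\Delta)$. Each lattice point of a sum of integral base polytopes is a sum of lattice points of the summands \cite[Corollary 46.2c]{Sch}. Hence $Q$ has $N_\ell(V)$ lattice points.

The fan of $X$ refines the normal fan of $Q$, and the vertex of $Q$ belonging to $\sigma$ is $b^\sigma-\ell\epsilon_{\sigma(m)}$. Therefore Brion's lattice point formula (\cite{Br1}; see \cite[Section 13.2]{CLS} for the version with a refined fan) gives
\[
\sum_{e\in Q\cap\ZZ^m}Z^e=\sum_\sigma\frac{Z^{b^\sigma}Z_{\sigma(m)}^{-\ell}}{\prod_{a=1}^{m-1}\bigl(1-Z_{\sigma(a+1)}/Z_{\sigma(a)}\bigr)}.
\]
We substitute $Z_i=1+z_i$. Then
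\[
\frac1{1-Z_{\sigma(a+1)}/Z_{\sigma(a)}}=\frac{Z_{\sigma(a)}}{z_{\sigma(a)}-z_{\sigma(a+1)}},
\]
and after dividing by $Z_1\cdots Z_m$ we obtain
\begin{equation}
\label{local}
\frac{\sum_{e\in Q\cap\ZZ^m}Z^e}{Z_1\cdots Z_m}
=\sum_\sigma\frac{(1+z_{\sigma(m)})^{-\ell-1}\prod_{i=1}^m(1+z_i)^{b^\sigma_i}}{\prod_{a=1}^{m-1}(z_{\sigma(a)}-z_{\sigma(a+1)})}.
\end{equation}

Now regard $z_i$ as the equivariant first Chern class of the character $\tau_i^{-1}$. The tangent weights of $X$ at $p_\sigma$ are the differences $z_{\sigma(a)}-z_{\sigma(a+1)}$, and $\beta$ restricts to $-z_{\sigma(m)}$. By Lemma~\ref{bundle}, the total Chern class $c(\Sc^\vee)$ restricts to $\prod_i(1+z_i)^{b^\sigma_i}$. By the localization formula \cite{EG}, the right hand side of \eqref{local} is thus the equivariant integral of $c(\Sc^\vee)(1-\beta)^{-\ell-1}$.

Both sides of \eqref{local} are power series in $z_1,\ldots,z_m$. Write $\delta_k$ for the integral in the statement. Comparing constant terms yields
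\[
N_\ell(V)=\int_Xc(\Sc^\vee)(1-\beta)^{-\ell-1}=\sum_{k=0}^{m-1}\binom{\ell+m-1-k}{m-1-k}\delta_k.
\]
It follows that $\sum_\ell N_\ell(V)(1-t)^\ell=\sum_k\delta_kt^{k-m}$ for $0<t<1$. So $h(t)=\sum_k\delta_kt^k$ by Proposition~\ref{hilbert}.
\end{proof}

\begin{Theorem}
\label{main}
Let $V$ be a multiplicity-free subvariety of a product of complex projective spaces. Then the $h$-vector of $R(V)$ is log-concave.
\end{Theorem}

\begin{proof}
If $L=W$, then $\Sc$ is trivial and $h(t)=1$. Otherwise let $\Kc\subset X\times W^*$ be the annihilator of $\Sc$, a bundle of rank $e\geq1$. For $V=V_G$, its general fiber is the space of admissible labelings with the rows rescaled. The exact sequence
\[
0\longrightarrow\Kc\longrightarrow X\times W^*\longrightarrow\Sc^\vee\longrightarrow0
\]
shows that $c(\Sc^\vee)=c(\Kc)^{-1}$, which is the total Segre class of $\Kc$.

Let $Y\subset X\times\PP(W^*)$ be the bundle of lines in $\Kc$. It is an irreducible projective variety of dimension $m+e-2$. Let $\xi$ be the restriction to $Y$ of the hyperplane class of $\PP(W^*)$. By the definition of Segre classes \cite[Section 3.1]{F}, the pushforward of $\xi^{e-1+k}$ to $X$ is $c_k(\Sc^\vee)$. Proposition~\ref{chern} and the projection formula give
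\[
h_k=\int_Y\xi^{e-1+k}\beta^{m-1-k},\qquad 0\leq k\leq m-1.
\]
Both $\xi$ and $\beta$ are pullbacks of hyperplane classes, and so they are nef. For two ample classes, the corresponding intersection numbers are positive and log-concave by the Khovanskii--Teissier inequalities \cite[Example 1.6.4]{L}. They therefore satisfy $h_j^{k-i}\geq h_i^{k-j}h_k^{j-i}$ for all $i<j<k$. These inequalities persist in the limit for nef classes. They include $h_k^2\geq h_{k-1}h_{k+1}$ and exclude internal zeros.
\end{proof}

Combining this with Corollary~\ref{free} and with \cite{KP}, we obtain our first main result.

\begin{Corollary}
\label{graphs}
Let $G$ be a bipartite graph. Then the $h$-vector of $K[G]$ is log-concave. Equivalently, the coefficients of the interior polynomial of any hypergraph form a log-concave, and hence unimodal, sequence.
\end{Corollary}

Let $G$ be a connected plane bipartite graph. By K\'alm\'an and Murakami \cite{KM}, the coefficient of the highest power of $z$ in the Homfly polynomial of the special alternating link of $G$ is $h(v^2)$, up to a power of $v$. So its nonzero coefficients are log-concave as well.

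All the inequalities may be equalities: a cycle of length $2m$ has $h(t)=1+t+\cdots+t^{m-1}$. Note also that squarefree initial ideals alone would not have been enough. Take a $2\times3$ matrix whose first row consists of squarefree monomials of degree $4$ and whose second row consists of variables, with no variable used twice. Its $2$-minors generate a toric ideal all of whose initial ideals are squarefree. By the Hilbert--Burch theorem its $h$-vector is $(1,2,3,4,5,3,2,1)$, which is not log-concave; see \cite{HKN} for such examples.

\section{Classes of $\gamma$-positive edge rings}
\label{classes}
The $h$-polynomial of a Gorenstein ring is palindromic. If its degree is $s$, it has a unique expansion
\[
h(t)=\sum_{k=0}^{\lfloor s/2\rfloor}\gamma_kt^k(1+t)^{s-2k}.
\]
One calls $h(t)$ {\em $\gamma$-positive} if all $\gamma_k\geq0$. The {\em Charney--Davis inequality} says that $(-1)^{s/2}h(-1)\geq0$ for even $s$. Its left hand side equals $\gamma_{s/2}$.

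By Ohsugi and Hibi \cite{OH}, $K[G]$ is Koszul if and only if $G$ is {\em chordal bipartite}, that is, every cycle of length at least $6$ has a chord. We shall use Corollary~\ref{depends} to replace such a graph by a simpler one. We say that a tree on the set of columns {\em supports} $G$ if each $N(i)$ is connected in it. A supporting tree on the set of rows is defined in the same way. The following fact is well known.

\begin{Lemma}
\label{trees}
A connected chordal bipartite graph has a supporting tree on its columns and a supporting tree on its rows.
\end{Lemma}

\begin{proof}
By \cite{HKS}, the rows and columns can be ordered so that the following holds: if $i<i'$, $j<j'$ and $ij$, $ij'$, $i'j$ are edges, then $i'j'$ is an edge. Suppose that a column $j$ has a neighbor which is also adjacent to a larger column. Let $i$ be the first such neighbor, and choose $p(j)\in N(i)$ with $p(j)>j$. Then every later such neighbor is adjacent to $p(j)$ too.

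The pairs $\{j,p(j)\}$ form a forest. In each set $N(i')$, repeated application of $p$ leads from any element to the largest one without leaving the set. Hence each $N(i')$ is connected in the forest, and the forest is a tree because $G$ is connected. The statement for the rows follows by symmetry.
\end{proof}

Let $H$ be any bipartite graph. A pair $(A,B)$, consisting of a set of rows and a set of columns, is {\em matchable} if the subgraph induced on $A\cup B$ has a perfect matching. Let $p_k(H)$ be the number of matchable pairs with $|A|=|B|=k$. We obtain $\widehat H$ from $H$ by adding a new row and a new column, each adjacent to all vertices on the other side, including the new one. Ohsugi and Tsuchiya \cite[Proposition 3.4]{OT} showed that the interior polynomial of $\widehat H$, and thus the $h$-polynomial of $K[\widehat H]$, is $\sum_kp_k(H)t^k$.

Now let $G$ be chordal bipartite, with supporting trees $T_1$ on the rows and $T_2$ on the columns. We define the {\em cell graph} $H$ as follows. Its rows are the edges of $T_1$ and its columns are the edges of $T_2$. We join $\{i,i'\}$ to $\{j,j'\}$ if $ij$, $ij'$, $i'j$ and $i'j'$ are all edges of $G$.

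\begin{Proposition}
\label{cell}
The $h$-polynomial of $K[G]$ is $\sum_kp_k(H)t^k$.
\end{Proposition}

\begin{proof}
We define a graph $G'$ with the same rows as $G$. Its columns are the edges of $T_2$ and one more vertex $\infty$. The row $i$ is joined to $\infty$ and to the edges of $T_2$ contained in $N(i)$. Since $G$ is connected, each edge of $T_2$ is contained in some $N(i)$, so $G'$ is connected.

Let $I$ be a nonempty set of rows. The union of the subtrees of $T_2$ induced on the sets $N(i)$, $i\in I$, is a forest on $N(I)$ with $c(I)$ components. So it has $\rho_G(I)$ edges. Consequently $G'_I$ is connected and has $\rho_G(I)+1$ columns, which shows that $\rho_{G'}=\rho_G$. By Corollary~\ref{depends}, $K[G]$ and $K[G']$ have the same $h$-polynomial.

The neighborhood of a column of $G'$ is either the set of all rows or the intersection of two subtrees of $T_1$. Hence $T_1$ supports $G'$, and we may repeat the construction with rows and columns interchanged. The resulting graph is $\widehat H$, and the assertion follows from \cite{OT}.
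\end{proof}

\begin{Theorem}
\label{gamma}
Let $G$ be a connected bipartite graph such that $K[G]$ is Koszul and Gorenstein, and let $s$ be the degree of its $h$-polynomial. After isolated vertices are deleted, the rows and the columns of the cell graph $H$ can be numbered $1,\ldots,s$ in such a way that the following hold.
\begin{enumerate}
\item[{\em (a)}] The relation $i\to j$, meaning that the row $i$ is adjacent to the column $j$, is reflexive and transitive.
\item[{\em (b)}] $\gamma_k$ is the number of matchable pairs $(A,B)$ of disjoint $k$-subsets of $[s]$.
\end{enumerate}
In particular, the $h$-polynomial of $K[G]$ is $\gamma$-positive.
\end{Theorem}

\begin{proof}
We may assume that $s\geq1$. By Proposition~\ref{cell} we have $h_k=p_k(H)$, and $h_k=h_{s-k}$ since $K[G]$ is Gorenstein.

(a) As $p_s(H)=1$, all maximum matchings of $H$ cover the same vertices. Every vertex which is not isolated is covered by some maximum matching. So after the deletion $H$ has a perfect matching, and we number the vertices such that it joins the row $i$ to the column $i$. Then $\to$ is reflexive, and it consists of $p_1(H)$ pairs.

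Let $(i,j)$ lie in the transitive closure of $\to$, say $i=i_0\to i_1\to\cdots\to i_a=j$ with distinct indices and $a\geq0$. Match the row $i_b$ with the column $i_{b+1}$ for $b<a$, and match each row outside this path with the column of the same number. This matching misses exactly the row $j$ and the column $i$. Hence the transitive closure consists of at most $p_{s-1}(H)$ pairs. Since $p_{s-1}(H)=p_1(H)$, the relation is transitive.

(b) We claim that a pair $(A,B)$ of subsets of $[s]$ is matchable if and only if $(A\setminus B,B\setminus A)$ is matchable. One direction follows from reflexivity. For the other, let $\phi\colon A\to B$ be a bijection with $i\to\phi(i)$ for all $i\in A$. Starting from $i\in A\setminus B$, apply $\phi$ until an element of $B\setminus A$ is reached. This defines a bijection from $A\setminus B$ to $B\setminus A$, and by transitivity it is a matching.

Thus each matchable pair arises in a unique way from a disjoint matchable pair by adding a subset of the remaining indices to both sides. A disjoint pair of $k$-subsets leaves $s-2k$ indices, so it contributes $t^k(1+t)^{s-2k}$ to $h(t)$.
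\end{proof}

Other criteria for palindromicity have been given for switching rook polynomials in \cite{NQR} and for bipartite edge rings in \cite{Ha}. Polynomials attached to a reflexive and transitive relation are studied in \cite{AC}. The Koszul assumption in Theorem~\ref{gamma} cannot be dropped: the edge ring of a hexagon is Gorenstein, with $h(t)=(1+t)^2-t$.

Let $\Pc$ be a simple polyomino and $K[\Pc]$ the residue class ring of its ideal of inner minors. Let $G$ be the graph whose rows and columns are the maximal horizontal and vertical edge intervals of $\Pc$, two of them being adjacent if they meet. The edges of $G$ are the vertices of $\Pc$, and its admissible labelings are those of \cite{HQS}. Qureshi, Shibuta and Shikama \cite{QSS} proved that $G$ is chordal bipartite and that $K[\Pc]\cong K[G]$. Corollary~\ref{graphs} and Theorem~\ref{gamma} now give the following.

\begin{Corollary}
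Let $\Pc$ be a simple polyomino. Then the $h$-vector of $K[\Pc]$ is log-concave. If $K[\Pc]$ is Gorenstein, then its $h$-polynomial is $\gamma$-positive and satisfies the Charney--Davis inequality.
\end{Corollary}

\end{document}
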